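# A pumping lemma for word equations with regular constraints and the exponent of periodicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a pumping lemma for word equations with regular constraints. If a solution assigns a sufficiently long word to a variable $X$, then one nonempty word can be inserted any number of times at fixed places, at least one of them in the value of $X$, and the result is always a solution. Hence every equation with infinitely many solutions has solutions of arbitrarily large exponent of periodicity. This proves the conjecture of Diekert, Natterer, and Thumm for all word equations and for constraints in all finite semigroups. For a fixed semigroup, the pumping threshold is singly exponential in the length of the equation.

## 1 Introduction

A solution of a word equation that contains a very high power can be turned into infinitely many solutions by raising that power. This classical fact is one of the foundations of Makanin's algorithm. In this article we prove a converse: no equation has infinitely many solutions while avoiding high powers altogether.

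### 1.1 The Conjecture

The *exponent of periodicity* of a solution $\sigma$ is the largest $k$ such that some $\sigma(X)$ has a factor $p^k$ with $p$ nonempty. Diekert, Natterer, and Thumm [5] conjecture the following; see also [6, Problem 1.1].

> *If a word equation has infinitely many solutions, then their exponents of periodicity are unbounded.*

They call a finite semigroup $S$ *nice* for a class of equations if this implication holds for all equations in the class with constraints in $S$. The conjecture thus says that the trivial semigroup is nice for all equations.

Their main theorem [5, Thm. 1] states that the semigroups in the variety $\mathbf{DLG}$, and by duality those in $\mathbf{DRG}$, are nice for quadratic equations. It extends the quadratic case without constraints, which they attribute to Laboureix, following ideas of Kharlampovich. They also derive from work of Ilie and Plandowski [12] that nilpotent semigroups are nice for two-variable equations. The sequel [6] treats quadratic equations in graph products of groups. Both papers report that the analogue for free groups follows from methods of Kharlampovich and Miasnikov and of Sela. To our knowledge, these are the strongest earlier results.

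### 1.2 Historical Background

The pumping of high powers goes back to Hmelevskiĭ [11] and Makanin [16]. Kościelski and Pacholski [15] obtained a singly exponential bound, and Schulz [21] included regular constraints; see [3] for an exposition. Plandowski and Schubert [19] studied the complexity of the maximal exponent of periodicity.

Two approaches describe the set of all solutions. The first is compression [18, 13, 4], which represents this set by a finite graph labeled with substitutions. It decides finiteness, but iterating a cycle of substitutions need not create high powers, as the Fibonacci words show. The second is geometric. It views a solution as a system of partial translations, as in Makanin's algorithm and in the Rips machine [9], and it underlies Sela's Makanin–Razborov diagrams for free semigroups [22]. There, high powers come from Dehn twists. For our purpose, such a twist must also produce positive words and respect the constraints.

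### 1.3 Our Contribution

We call a solution *pumpable in $X$* if it remains a solution when the same power $d^k$ of a fixed nonempty word is inserted at fixed places, at least one of them in the value of $X$, for every $k$ (Definition 5). Our main result is restated with an explicit constant as Theorem 18.

**Theorem 1.** *There is a bound $N(n,s)\in 2^{O(sn^2(n+\log s))}$ with the following property. Let $U=V$ be a word equation with $|UV|=n$ and with constraints in a semigroup of size $s$, and let $X$ occur in $UV$. Then every solution $\sigma$ with $|\sigma(X)|\ge N(n,s)$ is pumpable in $X$.*

**Corollary 2.** *Every finite semigroup is nice for the class of all word equations.*

This removes both hypotheses of [5, Thm. 1], proves the conjecture, and answers Problems 1–3 of [5] affirmatively. Theorem 1 says more: it applies to each variable separately, and it bounds the solutions of an equation with finitely many solutions by a single exponential (Section 6).

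The proof is elementary. We find a long range of lengths on which the number of factors, counted up to the identifications forced by the equation, is an affine function. On this range a certain extension graph is a forest. A counting argument then finds a part of the forest along which the solution can be twisted.

Several ideas are borrowed.

- Linking positions through occurrences of variables, and exploiting factors that never meet a cut, is standard; see [14, 18].
- The relation between affine complexity and acyclic extension graphs comes from Cassaigne's analysis of special factors [2] and from the theory of dendric shifts [1, 7].
- Our forest plays the role of Gaboriau's independent generators [8], and Sections 5.4 and 5.5 are modeled on the thin and surface cases of the Rips machine.
- Our twists generalize the pumping of nicely balanced equations in [5, Sec. 6.2].

No theorem from these works is needed in the proof of Theorem 1.

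## 2 Notation and Preliminaries

### 2.1 Words and Points

The *points* of a word $w$ are the integers $0,\dots,|w|$, regarded as the gaps between its letters. An interval $[x,y]$ of points has *length* $y-x$ and *spells* the factor $w[x,y]$ between $x$ and $y$. For a set $K$ of points, we write $K+j=\{x+j \mid x\in K\}$. Recall that a primitive word $p$ occurs in $pp$ only as a prefix and as a suffix.

### 2.2 Green's Relations

Throughout, $S$ is a finite semigroup with $s\geq 1$ elements, and $r=s+1$. We fix $\omega\ge1$ such that $x^\omega$ is idempotent for all $x\in S$. We use Green's relations and one standard fact about finite semigroups [17]: if $xy\sim_{\mathcal J}x$, then $xy\sim_{\mathcal R}x$.

Let $\mu:\Sigma^+\to S$ be a homomorphism.

**Lemma 3.** *The following hold.*

1. *Every word of length at least $r$ can be written as $udv$ with $d,v$ nonempty and $\mu(dv)=\mu(v)$.*
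2. *For every nonempty word $p$ we have $\mu(p^\omega p^r)=\mu(p^r)$.*
3. *Let $d,v$ be nonempty. If $v$ is a prefix of $dv$ and $\mu(dv)\sim_{\mathcal J}\mu(v)$, then $\mu(d^\omega v)=\mu(v)$.*

*Proof.* For (1), two nonempty suffixes have the same image. For (2), the element $\mu(p)^r$ lies in the cyclic group with identity $\mu(p)^\omega$.

For (3), the fact just recalled gives $\mu(dv)\sim_{\mathcal R}\mu(v)$. So $\mu(v)=\mu(d)\mu(v)y$ for some $y\in S^1$. Iterating, we obtain $\mu(v)=\mu(d)^\omega\mu(v)y^\omega$, and this element is fixed by left multiplication with $\mu(d)^\omega$. ∎

**Lemma 4.** *Let $Q\ge2$ and $|w|\ge rQ^s$. Then there are $\gamma\ge r$ and a factor $w'$ of $w$ of length $\gamma Q$ such that all factors of $w'$ of length at least $\gamma$ have $\mathcal J$-equivalent images.*

*Proof.* Let $w_0$ be a factor of length $rQ^s$. Suppose that $w_j$ has length $rQ^{s-j}$ with $j<s$. Either $w'=w_j$ and $\gamma=rQ^{s-j-1}$ are as required, or some factor of $w_j$ of length at least $\gamma$ has its image strictly $\mathcal J$-above $\mu(w_j)$. In the second case the same holds for the prefix $w_{j+1}$ of length $\gamma$ of this factor. Since $S$ has no strict chain of $s+1$ elements, the first case occurs for some $j<s$. ∎

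## 3 Word Equations

Let $\Sigma$ and $\mathcal X$ be disjoint finite sets of constants and variables, and let $\Omega=\Sigma\cup\mathcal X$. A *word equation with regular constraints* is a pair $E=(U=V,\mu)$ with $U,V\in\Omega^+$ and a homomorphism $\mu:\Omega^+\to S$. A *solution* is a homomorphism $\sigma:\Omega^+\to\Sigma^+$ that fixes the constants and satisfies $\sigma(U)=\sigma(V)$ and $\mu(\sigma(Y))=\mu(Y)$ for all $Y\in\mathcal X$.

We assume that every variable occurs in $UV$; a missing variable can be appended to both sides. We put $n=|UV|$.

### 3.1 Pumpable Solutions

We write $\exp(E)$ for the supremum of the exponents of periodicity of the solutions of $E$.

**Definition 5.** A solution $\sigma$ is *pumpable in* $X\in\mathcal X$ if there are a word $d\in\Sigma^+$ and factorizations $\sigma(Y)=u_{Y,0}\cdots u_{Y,m_Y}$ into possibly empty words, for all $Y\in\mathcal X$, such that $m_X\ge1$ and
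$$\sigma_k(Y)=u_{Y,0}\,d^k\,u_{Y,1}\,d^k\cdots d^k\,u_{Y,m_Y}$$
defines a solution for every $k\in\mathbb N$. ⋄

If some solution is pumpable, then clearly $\exp(E)=\infty$.

### 3.2 Cuts and Pairings

Fix a solution $\sigma$ and let $W=\sigma(U)=\sigma(V)$. Each of the $n$ occurrences of a symbol in $U$ or $V$ occupies an interval of $W$. The endpoints of these intervals are the *cuts*. There are at most $n$ of them, including $0$ and $|W|$.

For each variable choose one occurrence $[a,b]$. For each other occurrence $[a+t,b+t]$ of this variable, call $(a,b,t)$ a *pairing* of length $b-a$. There are fewer than $n$ pairings.

Let $\varphi$ map the points of $W$ to $\mathbb N$, and let $z$ be a word. We denote by $W_{\varphi,z}(x,y]$ the word obtained from $W[x,y]$ by inserting $z^{\varphi(i)}$ at every point $i$ with $x<i\le y$.

**Lemma 6.** *Let $d\in\Sigma^+$, and suppose that the following hold.*

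- (a) *$W_{\varphi,z}(a,b]=W_{\varphi,z}(a+t,b+t]$ for every pairing $(a,b,t)$ and every power $z$ of $d$.*
- (b) *If $\varphi(x)>0$, then there is a point $y>x$ such that $[x,y]$ contains no cut and $\mu(d\,W[x,y])=\mu(W[x,y])$.*
- (c) *We have $\varphi(x)>0$ for some point $x$ in an occurrence of $X$.*

*Then $\sigma$ is pumpable in $X$.*

*Proof.* Put $\sigma_k(Y)=W_{\varphi,d^k}(a,b]$, where $[a,b]$ is an occurrence of $Y$. By (a), the choice of the occurrence does not matter. By (b), nothing is inserted at a cut, so the constants are unchanged. Hence $\sigma_k(U)=W_{\varphi,d^k}(0,|W|]=\sigma_k(V)$.

Now delete the insertions from $\sigma_k(Y)$ from right to left. Each deleted word is followed by the corresponding factor $W[x,y]$ from (b), so the image under $\mu$ never changes. Finally, (c) gives $m_X\ge1$. ∎

## 4 Solutions with a High Power

We begin with the classical case. The argument is the usual translation into linear Diophantine equations [11, 15, 3]. We include it because we need the conclusion for a prescribed variable. Put
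$$\kappa=2^{7n}r .$$

**Proposition 7.** *If $\sigma(X)$ has a factor $p^\kappa$ with $p$ nonempty, then $\sigma$ is pumpable in $X$.*

*Proof.* We may assume that $p$ is primitive. A *$p$-point* of a word is a point at which an occurrence of $p^r$ starts. A *run* is a maximal progression $x,x+|p|,\dots,x+j|p|$ of $p$-points, and its *span* is $[x,x+(j+r)|p|]$.

By primitivity, the spans of distinct runs overlap in fewer than $|p|$ letters. As $r\ge2$, it follows that distinct $p$-points are at least $|p|$ apart, that runs do not interleave, and that a point lies in at most two spans. In particular, the result of inserting powers of $p$ at $p$-points depends only on the total exponent inserted in each run.

Introduce an unknown $y_\tau$ for each run $\tau$ of each word $\sigma(Y)$. Every occurrence of $Y$ places a copy of $\tau$ in some run of $W$. For each run $\theta$ of $W$, we require that the sum of the $y_\tau$ over the copies placed in $\theta$ by $U$ equals the corresponding sum for $V$.

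Given a solution $y$ of this system over $\mathbb N$, insert $p^{\omega k y_\tau}$ at the first point of each $\tau$. The two sides of the word equation remain equal. The constraints are preserved by Lemma 3(2), deleting insertions from right to left as before. It therefore suffices to find such a $y$ that is positive on a run of $\sigma(X)$.

If the span of $\theta$ has no cut in its interior, then its equation reads $y_\tau=y_{\tau'}$ with $|\tau|=|\tau'|$. Identify unknowns according to these equations. What remains is a system $Ay=0$ with at most $2n$ rows. The row of $\theta$ has at most two terms, plus one for each boundary between consecutive symbols of $U$ or of $V$ in the interior of its span. So there are at most $6n$ terms in total. Bounding a determinant by the product of the $\ell_1$-norms of its rows, we see that all minors of $A$ have absolute value at most $2^{6n}$.

Let $y^0_\tau=|\tau|$ and $b=Ay^0$. In the row of $\theta$, each side counts all points of $\theta$, except for some whose occurrence of $p^r$ has a cut in its interior. There are at most $rn$ such points in $W$, so $\|b\|_1\le rn$. By Cramer's rule, the vertices of the polyhedron $\{y\ge0\mid Ay=b\}$ have coordinates at most $2^{6n}rn$.

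The vector $y^0$ is the sum of a convex combination of these vertices and an element of the cone $\{y\ge0\mid Ay=0\}$; see [20, Ch. 8]. Some run $\tau$ of $\sigma(X)$ has $|\tau|\ge\kappa-r+1>2^{6n}rn$. So the cone contains a vector with $y_\tau>0$. Since the cone is rational, it contains an integral one. ∎

## 5 The Main Result

We fix the constants
$$q=10(n+2),\qquad R=(\kappa q)^{q+6},\qquad Q=(2R)^{3n+2},\qquad N(n,s)=rQ^s .$$

**Standing assumption.** In this section, $\sigma$ is a solution with $|\sigma(X)|\ge N(n,s)$ that is *not* pumpable in $X$. All lemmas are proved under this assumption, and together they lead to a contradiction.

By Proposition 7 and Lemma 4, there are $\gamma\ge r$ and an interval $I$ of length $|I|=\gamma Q$ inside an occurrence of $X$ such that the word $W[I]$ spelled by $I$ has two properties.

- **(I1)** It contains no $\kappa$-th power of a nonempty word.
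- **(I2)** All its factors of length at least $\gamma$ have $\mathcal J$-equivalent images.

From now on the two endpoints of $I$ also count as cuts, so there are at most $n+2$ cuts.

### 5.1 Windows and Scales

Let $\alpha,\beta\in\mathbb N$ with $\alpha+\beta\le|I|$. The *$(\alpha,\beta)$-window* of a point $x$ is $[x-\alpha,x+\beta]$; it may extend beyond the ends of $W$.

Define a graph $G_{\alpha,\beta}$ on the points of $W$. For each pairing $(a,b,t)$ and each $x$ whose window lies in $[a,b]$, it has a *link* between $x$ and $x+t$. Loops and parallel links are allowed. The components of $G_{\alpha,\beta}$ are the *$(\alpha,\beta)$-classes*.

A class is *inner* if the window of one of its points lies in $I$. In this case the windows of all its points spell the same factor of $W[I]$.

Let $G^*_{\alpha,\beta}$ be $G_{\alpha,\beta}$ with one new vertex, linked to every point whose window lies in $I$. For fixed $L=\alpha+\beta$, changing $\alpha$ merely translates all links, and points whose windows extend beyond $W$ are isolated. So, up to isomorphism, both graphs depend only on $L$. Let $C(L)$ be the number of classes and $C_I(L)$ the number of inner classes. Then $G^*_{\alpha,\beta}$ has $C(L)-C_I(L)+1$ components.

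**Lemma 8.** *There are $h\ge\gamma$ and $\ell=Rh$ with $3\ell\le|I|$ such that no pairing has its length in $[2h,2\ell]$, and $C$ and $C_I$ are affine on $[2h,2\ell]$.*

*Proof.* Let $\nu(L)$ be the dimension of the cycle space of $G_{\alpha,\beta}$ over $\mathbb F_2$. The graphs $G_{\alpha+1,\beta}$ and $G_{\alpha,\beta+1}$ are subgraphs of $G_{\alpha,\beta}$, and their intersection is $G_{\alpha+1,\beta+1}$. The dimension formula for the sum of their cycle spaces gives
$$2\nu(L+1)-\nu(L+2)\le\nu(L).$$
Increasing $L$ by one deletes at most $n$ links. Thus $\nu(L)-\nu(L+1)$ is a nonincreasing sequence of integers between $0$ and $n$. Consequently, at most $n$ values of $L$ satisfy $\nu(L-1)+\nu(L+1)\ne2\nu(L)$. The same argument applies to the dimension $\nu^*(L)$ of the cycle space of $G^*_{\alpha,\beta}$.

Call these values for $\nu$ and $\nu^*$, as well as the lengths of the pairings, *exceptional*. There are at most $3n$ exceptional values. The intervals $[2h,2Rh]$ with $h=\gamma(2R)^j$ and $0\le j\le3n$ are pairwise disjoint, so one of them contains no exceptional value. It satisfies $3Rh\le\gamma Q=|I|$.

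On this interval, $\nu$ and $\nu^*$ are affine. So are the numbers of links in both graphs, because an interval of length $\lambda$ contains $\max\{0,\lambda-L+1\}$ windows. The number of components of a graph is the number of vertices, minus the number of links, plus the dimension of the cycle space. Hence $C$ and $C-C_I+1$ are affine. ∎

We fix these values of $h$ and $\ell$.

### 5.2 The Extension Forest

**Definition 9.** The bipartite graph $H$ has the $(\ell,h)$-classes as *left vertices*, the $(h,\ell)$-classes as *right vertices*, and the $(\ell,\ell)$-classes as *edges*. The *left end* and the *right end* of an edge are the left and the right vertex containing it. Left and right vertices are distinct even if they are equal as sets. ⋄

Thus every point lies in one edge and in its two ends, and each vertex is partitioned by the edges incident with it. Both ends of an inner edge are inner. Let $H_I$ be the subgraph formed by the inner vertices and the inner edges.

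**Lemma 10.** *The graph $H$ is a forest, and the point sets of its trees are the $(h,h)$-classes. The tree of an inner $(h,h)$-class contains exactly one component of $H_I$.*

*Proof.* A pairing that contributes a link to $G_{h,h}$ has length at least $2h$, and hence greater than $2\ell$. So every link of $G_{h,h}$ belongs to $G_{\ell,h}$ or to $G_{h,\ell}$. It follows that the components of $H$ correspond to the $(h,h)$-classes.

The number of vertices of $H$ minus its number of edges is
$$2C(h+\ell)-C(2\ell)=C(2h).$$
This is the number of components, so $H$ is a forest.

Therefore $H_I$ is a forest, too, and it has $2C_I(h+\ell)-C_I(2\ell)=C_I(2h)$ components. Since $|I|\ge2\ell$, an $(h,h)$-class is inner if and only if it contains an inner vertex. There are $C_I(2h)$ such classes, so each contains exactly one component of $H_I$. ∎

We call the trees of inner $(h,h)$-classes *inner trees*. A point is *marked* if it is at distance at most $h$ from a cut. A vertex is *marked* if it contains a marked point. The number of marked vertices is at most $2(n+2)(2h+1)$, and hence at most
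$$M=qh .$$

**Lemma 11.** *The following hold.*

1. *Every inner tree has a marked vertex.*
2. *The graph $H_I$ has more than $\ell/\kappa$ vertices, and its degrees are at most $\kappa q$.*

*Proof.* (1) Suppose that an inner $(h,h)$-class $K$ has no marked point. The word $W[x,x+h]$ is the same for all $x\in K$. Write it as $udv$ according to Lemma 3(1), and let $\varphi$ be the indicator function of $K+|ud|$.

For $x\in K$, the window $[x-h,x+h]$ contains no cut. So if it meets one of the two intervals of a pairing, it lies in that interval, and the corresponding translate of $x$ belongs to $K$. This gives condition (a) of Lemma 6. Condition (b) holds because $\mu(dv)=\mu(v)$, and (c) holds because $K$ is inner. Hence $\sigma$ is pumpable in $X$, a contradiction.

(2) Let $x<y$ lie in the same inner vertex. Their windows spell the same word, so this word has a factor of length $\ell$ with period $y-x$, unless $y-x>\ell$. By (I1), we get $y-x>\ell/\kappa$ in either case. Since $|I|\ge3\ell$, there are $\lfloor\ell/\kappa\rfloor+1$ consecutive points whose $(\ell,h)$-windows lie in $I$. They belong to distinct inner left vertices.

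Every inner edge contains a point at distance at most $\ell$ from a cut. Otherwise every link of $G_{h,h}$ at one of its points would be a link of $G_{\ell,\ell}$. The edge would then be an inner $(h,h)$-class without marked points, contrary to (1). By the spacing shown above, an inner vertex has at most $2\kappa$ points within distance $\ell$ of a given cut. So its degree in $H_I$ is at most $2\kappa(n+2)\le\kappa q$. ∎

### 5.3 Lanes and Twists

A point $x$ is *critical* if $x$ or $x+1$ is at distance exactly $0$, $h$, or $\ell$ from some cut. There are at most $q$ critical points. For a set $B$ of vertices, we say that $B$ contains a point if one of its members does. A *boundary edge* of $B$ is an edge with exactly one end in $B$.

**Lemma 12.** *The following hold.*

1. *Let $\alpha,\beta\in\{h,\ell\}$, and let $K$ be an $(\alpha,\beta)$-class without critical points. Then $K+1$ is an $(\alpha,\beta)$-class. If the window of $x\in K$ lies in $I$, then so does that of $x+1$. If $K$ has no marked point, then neither has $K+1$.*
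2. *Let $B$ be a set of vertices containing no critical point. Then $B+1=\{u+1\mid u\in B\}$ is a set of vertices, where left stays left and right stays right. For each $u\in B$, the map $e\mapsto e+1$ is a bijection from the edges at $u$ onto the edges at $u+1$. In particular, the boundary edges of $B+1$ are the shifts of those of $B$, and $B+1$ is connected if $B$ is.*

*Proof.* Let $a<b$ be cuts. If exactly one of the windows of $x$ and $x+1$ lies in $[a,b]$, then $x+\beta=b$ or $x+1-\alpha=a$, so $x$ is critical. Apply this to $I$ and to both intervals of every pairing. It shows that, for $x\in K$, the neighbors of $x+1$ in $G_{\alpha,\beta}$ are exactly the shifts of the neighbors of $x$. Moreover, if $x+1$ is marked and $x$ is not, then $x$ is critical. This proves (1).

Item (2) follows by applying (1) to each $u\in B$ and to the edges that partition $u$. ∎

Call an edge *critical* if it contains a critical point. By Lemma 12, the map $e\mapsto e+1$ sends noncritical inner edges injectively to inner edges. So the inner edges are partitioned into maximal sequences
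$$e,\ e+1,\ \dots,\ e+j$$
in which exactly the last edge is critical. We call these sequences *lanes* and order each lane as displayed. There are at most $q$ lanes. The edges of a lane will in general belong to different trees.

For a function $\psi$ on the vertices of $H$ and an edge $g$, let
$$\partial\psi(g)=\psi(\text{left end of }g)-\psi(\text{right end of }g).$$

**Definition 13.** A *twist* consists of an inner tree $T$, two distinct edges $e,f$ of $T$ in the same lane, and a function $\psi$ from the vertices of $H$ to $\mathbb N$ with the following properties.

- **(T1)** $\psi$ vanishes outside $T$ and on all marked vertices.
- **(T2)** $\partial\psi(e)=1$, $\partial\psi(f)=-1$, and $\partial\psi(g)=0$ for all other edges $g$.
- **(T3)** $\psi$ vanishes on both ends of each edge strictly between $e$ and $f$ in their lane. ⋄

A twist prescribes two ways of inserting a word, one by left vertices and one by right vertices. The next proof shows that they give the same result.

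**Lemma 14.** *A twist makes $\sigma$ pumpable in $X$. Hence there is no twist.*

*Proof.* Write $\{e,f\}=\{g,g+\delta\}$ with $\delta>0$. The edges $g,g+1,\dots,g+\delta$ are pairwise disjoint, so the intervals $[x,x+\delta]$ with $x\in g$ are pairwise disjoint. They all spell the same word $d$, since each inner edge $g+i$ determines the letter following its points. None of the points $x,\dots,x+\delta-1$ is critical.

Let $\varphi(x)$ and $\varphi'(x)$ be the values of $\psi$ on the left and on the right vertex containing $x$, respectively. Both functions vanish on marked points, and they agree outside $e\cup f$. We verify the conditions of Lemma 6 for $\varphi$ and the word $d^\omega$.

*Condition (a).* Let $z$ be a power of $d$. We first claim that
$$W_{\varphi,z}(y,y']=W_{\varphi',z}(y,y']\qquad\text{for all critical points } y\le y'. \tag{$*$}$$
Indeed, each interval $[x,x+\delta]$ with $x\in g$ is either contained in $(y,y']$ or disjoint from it. By (T3), the two insertions turn this interval into
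$$z^{\varphi(x)}\,d\,z^{\varphi(x+\delta)}\quad\text{and}\quad z^{\varphi'(x)}\,d\,z^{\varphi'(x+\delta)} .$$
These words are powers of $d$, and they have equal length by (T2). Outside these intervals $\varphi=\varphi'$. This proves $(*)$.

Now consider a pairing $(a,b,t)$. If $b-a<2h$, then all points of both its intervals are marked, and nothing is inserted. Otherwise $b-a>2\ell$, and we split $(a,b]$ at $a+\ell$.

- Let $a<x\le a+\ell$. Either $x\le a+h$, so that $x$ and $x+t$ are marked, or $[x-h,x+\ell]\subseteq[a,b]$, so that they lie in the same right vertex. In both cases $\varphi'(x)=\varphi'(x+t)$.
- Let $a+\ell<x\le b$. Either $x\ge b-h$, so that $x$ and $x+t$ are marked, or $[x-\ell,x+h]\subseteq[a,b]$, so that they lie in the same left vertex. In both cases $\varphi(x)=\varphi(x+t)$.

The points $a$, $a+\ell$, $a+t$, and $a+t+\ell$ are critical. Using $(*)$ twice, we obtain
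$$\begin{aligned}
W_{\varphi,z}(a,b]&=W_{\varphi',z}(a,a+\ell]\cdot W_{\varphi,z}(a+\ell,b]\\
&=W_{\varphi',z}(a+t,a+t+\ell]\cdot W_{\varphi,z}(a+t+\ell,b+t]\\
&=W_{\varphi,z}(a+t,b+t].
\end{aligned}$$

*Condition (b).* The word $v=W[x,x+h]$ is the same for all points $x$ of $T$. Choose $x\in g$ whose $(\ell,\ell)$-window lies in $I$. By Lemma 12(1), the window of $x+\delta$ lies in $I$, too. Both $x$ and $x+\delta$ are points of $T$. Hence $W[x,x+\delta+h]=dv$ is a factor of $W[I]$ with prefix $v$.

Since $|v|=h\ge\gamma$, property (I2) and Lemma 3(3) give $\mu(d^\omega v)=\mu(v)$. Every point $y$ with $\varphi(y)>0$ is an unmarked point of $T$. So $[y,y+h]$ contains no cut and spells $v$.

*Condition (c).* By (T2), $\varphi$ is positive on $e$, and the inner edge $e$ contains a point of $I$. ∎

It remains to show that a forest as large as $H_I$ cannot avoid twists.

### 5.4 Pendant Edges and Branches

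Let $e$ be an inner edge in the tree $T$. We call $e$ *pendant* if one of the two components of $T-e$ has no marked vertex. This component is unique by Lemma 11(1), and we call it the *branch* $B(e)$. The *sign* of $e$ is $\partial\mathbf 1_{B(e)}(e)\in\{1,-1\}$. An inner edge that is not pendant is a *core edge*. Let $\zeta$ be the number of core edges.

**Lemma 15.** *Every vertex lies in the branches of at most $q$ pendant edges.*

*Proof.* Call two distinct pendant edges a *good pair* if they lie in the same tree and in the same lane, and if they have opposite signs or nested branches. Suppose that a good pair exists, and choose one, $\{e,f\}$, at minimal distance in its lane.

Let $g$ lie strictly between $e$ and $f$. If $g$ has an end in $B(e)$, then both its ends lie in $B(e)$. So $g$ is pendant with $B(g)\subseteq B(e)$, and $\{e,g\}$ is a closer good pair. Thus $g$ has no end in $B(e)$ and, likewise, none in $B(f)$.

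If the signs of $e$ and $f$ are opposite, put $\psi=\mathbf 1_{B(e)}+\mathbf 1_{B(f)}$. Otherwise we may assume that $B(f)\subseteq B(e)$, and we put $\psi=\mathbf 1_{B(e)}-\mathbf 1_{B(f)}$. In both cases $\psi$ is a twist, after exchanging $e$ and $f$ if necessary. By Lemma 14, there is therefore no good pair.

The pendant edges whose branches contain a vertex $u$ all lie on the path from $u$ to any fixed marked vertex of its tree. Their branches are nested, so these edges lie in distinct lanes. ∎

**Lemma 16.** *We have $\ell/\kappa<(M+2\zeta)(\kappa q)^{q+1}$.*

*Proof.* For each marked vertex $w$ of an inner tree, call the inner vertex nearest to $w$ its *anchor*. It is unique because, by Lemma 10, the part of $H_I$ in this tree is a subtree. There are at most $M$ anchors.

Let $u$ be an inner vertex, and let $w$ be a marked vertex of its tree. The path from $u$ to $w$ stays in $H_I$ until it reaches the anchor of $w$. Follow it until it reaches this anchor or an end of a core edge. Every edge traversed is pendant, and its branch contains $u$, because $w$ is on the other side. By Lemma 15, at most $q$ edges are traversed.

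So every vertex of $H_I$ is within distance $q$ in $H_I$ of one of at most $M+2\zeta$ vertices. The claim follows from Lemma 11(2). ∎

### 5.5 Core Segments and Blocks

A *core segment* is a maximal sequence of consecutive core edges in a lane.

**Lemma 17.** *There are at most $3q^2$ core segments, and each has at most $6qM$ edges. Hence $\zeta\le18q^3M$.*

*Proof.* The first edge of a core segment is either the first edge of its lane, or it is $e+1$ for a pendant edge $e$. In the second case, $B(e)$ contains a critical point. Otherwise, by Lemma 12, the set $B(e)+1$ would be a connected set of unmarked vertices with $e+1$ as its only boundary edge, and $e+1$ would be pendant.

At most $2q$ vertices contain a critical point, and each lies in at most $q$ branches. So there are at most $q+2q^2\le3q^2$ core segments.

Now fix a core segment $\Lambda$ with first edge $e_0$. A *block* is a component of $H-\Lambda$ that is incident with an edge of $\Lambda$. The blocks are the nodes of a forest with edge set $\Lambda$ and without isolated nodes. Every leaf of this forest contains a marked vertex, since $\Lambda$ consists of core edges.

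Call a block *plain* if it has degree two and no marked vertex. At most $M$ blocks contain a marked vertex. Blocks of degree at least three are fewer than leaves, so there are at most $M$ of them. Thus at most $2M$ blocks are not plain. Suppressing the plain blocks, we see that $\Lambda$ is the union of fewer than $2M$ paths whose interior nodes are plain.

Let $g_1,\dots,g_j$ be the edges of such a path, and let $B_i$ be the plain block between $g_i$ and $g_{i+1}$. It suffices to show that $j\le3q$. We proceed in three steps.

*Step 1: each $B_i$ contains the left ends of both $g_i$ and $g_{i+1}$, or the right ends of both.* Otherwise $\mathbf 1_{B_i}$ is a twist. Here (T3) holds because the edges between $g_i$ and $g_{i+1}$ in the lane belong to $\Lambda$, and $B_i$ is incident with no further edge of $\Lambda$.

*Step 2: the sequence $g_1,\dots,g_j$ is monotone in the lane.* By Step 1, blocks with left ends and blocks with right ends alternate along the path. So $\mathbf 1_{B_i}+\mathbf 1_{B_{i+1}}$ satisfies (T1) and (T2) for the edges $g_i$ and $g_{i+2}$, in a suitable order. The only other edge of $\Lambda$ incident with its support is $g_{i+1}$. Since there is no twist, $g_{i+1}$ lies between $g_i$ and $g_{i+2}$. Reversing the path if necessary, we may therefore write $g_{i+1}=g_i+\delta_i$ with $\delta_i>0$ for all $i<j$.

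*Step 3: the path is short.* Call a block *singular* if it contains a critical point, or is incident with the last edge of $\Lambda$, or contains the ends of $e_0-1$ (in case this set is an edge). There are at most $2q+3$ singular blocks.

Let $B$ be a block that is not singular. The shift by one sends its boundary edges into $\Lambda$, and it sends the edges within $B$ to edges outside $\Lambda$. By Lemma 12(2), the set $B+1$ is therefore a block, and its boundary edges are the shifts of those of $B$.

Suppose that, shifting $B_i$ step by step, we meet no singular block among $B_i,B_i+1,\dots,B_i+\delta_i-1$. Then $B_i+\delta_i$ is a block. By Step 1, it contains the same end of $g_i+\delta_i=g_{i+1}$ as $B_i$ does. Hence $B_i+\delta_i=B_i$, which is impossible because the least points of these two sets differ.

So there is a least $t_i$ with $0\le t_i<\delta_i$ such that $B_i+t_i$ is a singular block. The earlier of its two boundary edges is $g_i+t_i$, which is at or after $g_i$ and strictly before $g_{i+1}$. These singular blocks are therefore distinct for distinct $i$. It follows that $j-1\le2q+3$, and so $j\le3q$. ∎

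We can now conclude. The following is Theorem 1 with its explicit constant.

**Theorem 18.** *Let $E=(U=V,\mu)$ be a word equation with $|UV|=n$ and with constraints in a semigroup of size $s$. Put $q=10(n+2)$ and $\kappa=2^{7n}(s+1)$. If $X$ occurs in $UV$ and $\sigma$ is a solution with*
$$|\sigma(X)|\ \ge\ N(n,s)=(s+1)\bigl(2(\kappa q)^{q+6}\bigr)^{(3n+2)s},$$
*then $\sigma$ is pumpable in $X$.*

*Proof.* Otherwise the standing assumption holds. Lemmas 16 and 17, together with $M=qh$, give
$$\frac{Rh}{\kappa}=\frac{\ell}{\kappa}<37q^3M(\kappa q)^{q+1}=37q^4h(\kappa q)^{q+1}.$$
Since $q\ge40$, this yields $R<q^5\kappa(\kappa q)^{q+1}\le(\kappa q)^{q+6}=R$, a contradiction. ∎

## 6 Consequences

*Proof of Corollary 2.* If $E$ has infinitely many solutions, then some variable takes arbitrarily long values, since $\Sigma$ and $\mathcal X$ are finite. By Theorem 18, some solution is pumpable. Hence $\exp(E)=\infty$. ∎

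The result extends to systems and to free monoids by the reductions in [5, Sec. 3]. A system becomes a single equation if we join its equations by a new constant and map that constant to a zero adjoined to $S$. Over a free monoid, we first delete the variables that the given solution maps to the empty word.

Theorem 18 also applies to a single variable whose values may be much shorter than those of the others.

**Corollary 19.** *Let $L=\{\sigma(X)\mid\sigma\text{ solves }E\}$. Then exactly one of the following holds.*

1. *Every word in $L$ has length less than $N(n,s)$.*
2. *There are $m\ge1$, words $u_0,\dots,u_m$, and a nonempty word $d$ such that $u_0d^ku_1\cdots d^ku_m\in L$ for all $k\in\mathbb N$.*

In particular, no infinite language that avoids $k$-th powers for some fixed $k$ is expressible, in the sense of [14], by word equations with regular constraints. Moreover, the set of lengths of an infinite expressible language contains an infinite arithmetic progression.

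**Corollary 20.** *Fix $S$. If $E$ has finitely many solutions, then each of them satisfies $|\sigma(U)|\in2^{O(n^3)}$.*

*Proof.* No solution is pumpable, so $|\sigma(U)|\le n\,N(n,s)$. ∎

**Example 21.** An exponential threshold cannot be avoided. Let $S=\{0,1\}$ under multiplication, map the constant $\#$ to $0$, and map the constant $\mathtt a$ and all variables to $1$. The equation
$$X_1\#X_2\#\cdots\#X_k=\mathtt{aa}\#X_1X_1\#\cdots\#X_{k-1}X_{k-1}$$
has length $n=5k-2$. Its only solution is $\sigma(X_i)=\mathtt a^{2^i}$. So for these $n$, any valid threshold exceeds $2^{n/5}$. ⋄

## 7 Conclusion and Open Problems

Over free semigroups and monoids, an infinite solution set always has unbounded exponent of periodicity, whatever the regular constraints. The structure of the constraint semigroup plays no role, because Lemma 4 lets us work where all long factors lie in one $\mathcal J$-class.

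We have not tried to optimize the threshold. Note also that our argument only lengthens solutions, so it gives no bound on a shortest solution when there are infinitely many.

**Problem 1.** For a fixed semigroup $S$, does Theorem 1 hold with a threshold in $2^{O(n)}$?

Our proof does not cover equations with involution. There, an insertion of $d^k$ forces insertions of $\overline d^{\,k}$ at the mirror points, and these may fall between the two edges of a twist. In particular, Problem 5 of [5], on rational constraints in free groups, remains open.

**Problem 2.** Does Corollary 2 hold in free monoids with involution?

Finally, Theorem 1 does not extend to length constraints. Gambhir [10] uses word equations and length equalities to define an infinite set of lengths in which each element is at least twice the previous one. Such a set contains no infinite arithmetic progression. We do not settle Problem 4 of [5], which concerns length constraints for equations of the form $XAY=YBX$.

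## References

1. V. Berthé, C. De Felice, F. Dolce, J. Leroy, D. Perrin, C. Reutenauer, and G. Rindone. Acyclic, connected and tree sets. *Monatsh. Math.* 176, 2015.
2. J. Cassaigne. Complexité et facteurs spéciaux. *Bull. Belg. Math. Soc.* 4, 1997.
3. V. Diekert. Makanin's algorithm. In M. Lothaire, *Algebraic Combinatorics on Words*. Cambridge University Press, 2002.
4. V. Diekert, A. Jeż, and W. Plandowski. Finding all solutions of equations in free groups and monoids with involution. *Inform. and Comput.* 251, 2016.
5. V. Diekert, S. Natterer, and A. Thumm. Quadratic word equations with regular constraints and the exponent of periodicity. arXiv:2511.08208, 2025.
6. V. Diekert, S. Natterer, and A. Thumm. Quadratic equations in graph products of groups and the exponent of periodicity. arXiv:2602.22123, 2026.
7. F. Dolce and D. Perrin. Eventually dendric subshifts. arXiv:1807.05124, 2018.
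8. D. Gaboriau. Générateurs indépendants pour les systèmes d'isométries de dimension un. *Ann. Inst. Fourier* 47, 1997.
9. D. Gaboriau, G. Levitt, and F. Paulin. Pseudogroups of isometries of $\mathbb R$ and Rips' theorem on free actions on $\mathbb R$-trees. *Israel J. Math.* 87, 1994.
10. S. Gambhir. Satisfiability of word equations with length constraints is undecidable. arXiv:2612.13897, 2026.
11. Ju. I. Hmelevskiĭ. *Equations in Free Semigroups*. Proc. Steklov Inst. Math. 107. American Mathematical Society, 1976.
12. L. Ilie and W. Plandowski. Two-variable word equations. *RAIRO Theor. Inform. Appl.* 34, 2000.
13. A. Jeż. Recompression: a simple and powerful technique for word equations. *J. ACM* 63, 2016.
14. J. Karhumäki, F. Mignosi, and W. Plandowski. The expressibility of languages and relations by word equations. *J. ACM* 47, 2000.
15. A. Kościelski and L. Pacholski. Complexity of Makanin's algorithm. *J. ACM* 43, 1996.
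16. G. S. Makanin. The problem of solvability of equations in a free semigroup. *Mat. Sbornik* 103, 1977.
17. J.-É. Pin. *Varieties of Formal Languages*. North Oxford Academic, 1986.
18. W. Plandowski and W. Rytter. Application of Lempel-Ziv encodings to the solution of word equations. In *ICALP 1998*, LNCS 1443.
19. W. Plandowski and A. Schubert. On the complexity of computation maximal exponent of periodicity of word equations and expressible relations (note). *Theoret. Comput. Sci.* 792, 2019.
20. A. Schrijver. *Theory of Linear and Integer Programming*. Wiley, 1986.
21. K. U. Schulz. Makanin's algorithm for word equations: two improvements and a generalization. In *Word Equations and Related Topics*, LNCS 572, 1992.
22. Z. Sela. Word equations: pairs and their Makanin–Razborov diagrams. arXiv:1607.05431.
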